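# Confinement, maximal blow-up rate, and rigidity of bubble towers for the non-radial energy-critical heat equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study all global finite-energy solutions of the energy-critical heat equation on $\mathbb R^N$, $N\ge7$. Nothing is assumed about symmetry, sign, the profiles of the bubbles, or their relative positions. We prove that the bubbles cannot spread, escape to infinity, or all collapse to one point. If the limiting energy is less than $J+1$ times that of the ground state, we prove the optimal bound
$$\|u(t)\|_{L^\infty}\lesssim t^{\frac{N-2}{4}\left[\left(\frac{N-2}{N-6}\right)^{J-1}-1\right]}.$$
A solution that attains this rate along a single sequence of times is asymptotically a tower of $J$ ground states, with alternating signs and explicit scales. We also classify nested collisions of ground states, and all infinite-time blow-up below three times the ground state energy. The general results rest on conservation laws for clusters of bubbles and use no spectral information.

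## 1. Introduction

This paper concerns the long-time behavior of real solutions of the *energy-critical heat equation*
$$\partial_tu=\Delta u+|u|^{\frac4{N-2}}u,\qquad (t,x)\in[0,\infty)\times\mathbb R^N.\tag{NLH}$$
Throughout, $N\ge7$, $D=\frac{N-2}2$, and $g_{\lambda,z}=\lambda^{-D}g(\frac{\cdot-z}\lambda)$. The equation is locally well-posed in $\dot H^1$ and invariant under $u(t)\mapsto u(t/\lambda^2)_{\lambda,z}$. It dissipates the scale-invariant *energy*:
$$E[u]=\int e(u),\qquad e(u)=\tfrac12|\nabla u|^2-\tfrac{N-2}{2N}|u|^{\frac{2N}{N-2}},\qquad \frac d{dt}E[u]=-\|\partial_tu\|_{L^2}^2 .$$

A *bubble* is a nonzero stationary solution in $\dot H^1$. The one of least energy is the *ground state* $W=(1+\frac{|x|^2}{N(N-2)})^{-D}$. There are also many sign-changing bubbles [4, 6]. They are not classified, and they are not known to be non-degenerate in general.

**Definition 1.1.** A *finite-energy global solution* is a solution $u\in C([0,\infty);\dot H^1)$ with $\liminf_{t\to\infty}\|u(t)\|_{\dot H^1}<\infty$. A *bubble decomposition* of $u$ along $t_n\to\infty$ is an expansion
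$$u(t_n)=\sum_{i}Q_{i,n}+o_{\dot H^1}(1),\qquad Q_{i,n}=(Q_i)_{\lambda_{i,n},z_{i,n}},\tag{1.1}$$
into finitely many bubbles with *asymptotically orthogonal* parameters:
$$\frac{\lambda_{i,n}}{\lambda_{j,n}}+\frac{\lambda_{j,n}}{\lambda_{i,n}}+\frac{|z_{i,n}-z_{j,n}|^2}{\lambda_{i,n}\lambda_{j,n}}\to\infty\qquad(i\ne j).$$

Every sequence $t_n\to\infty$ has a subsequence along which (1.1) holds; see Aryan [1] and Lemma 2.1 below. Put
$$M=\lim_{t\to\infty}E[u(t)]/E[W],\qquad J=\lfloor M\rfloor .$$
Thus $J$ is the largest number of bubbles that the energy allows, and $J=0$ exactly when $u(t)\to0$ in $\dot H^1$.

The expansion (1.1) gives no information on the size of the parameters. For $N\ge7$ their behavior has been classified in three settings.

- Collot, Merle and Raphaël [3] treated solutions close to one ground state.
- Kim and Merle [11] treated radial solutions. The nonzero asymptotic states are bubble towers, of the kind constructed by del Pino, Musso and Wei [5].
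- Kim and Merle [12] treated non-radial solutions for which, along a sequence of times, all profiles are $\pm W$, the scales are bounded, and the centers converge to distinct points. Under non-degeneracy conditions they found three rates. They left open both collisions and unbounded parameters.

These proofs linearize around $W$. The aim here is to find the rigidity that survives for *every* solution, when the profiles are unknown and the bubbles may collide.

### 1.1. Main results

Let $\Lambda=x\cdot\nabla+D$, and set
$$\alpha_k=\frac12\Big(\frac{N-2}{N-6}\Big)^{k-1}-\frac12,\qquad \kappa_0=\frac{D\int W^{\frac{N+2}{N-2}}}{\|\Lambda W\|_{L^2}^2},\qquad\kappa_\infty=(N(N-2))^D .$$
Note that $\alpha_1=0$ and
$$(D-2)\alpha_k=1+D\alpha_{k-1}.\tag{1.2}$$
Given a ground state $W_{\lambda^*,z^*}$, a point $x$, and an integer $h\ge1$, define the tower
$$\mathcal T_{h,x}(t)=\sum_{k=2}^h(-1)^{k-1}W_{c_kt^{-\alpha_k},\,x},\qquad c_2^{D-2}=\frac{\alpha_2}{\kappa_0W_{\lambda^*,z^*}(x)},\quad c_k^{D-2}=\frac{\alpha_kc_{k-1}^D}{\kappa_0}\ \ (k\ge3).\tag{1.3}$$

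In the next four statements, $N\geq 7$ and $u$ is any finite-energy global solution with $J\ge1$.

**Theorem 1.2** (Maximal rate and its rigidity).

1. *We have $\|u(t)\|_{L^\infty}\lesssim t^{D\alpha_J}$ for $t\ge1$.*
2. *If $\limsup_{t\to\infty}t^{-D\alpha_J}\|u(t)\|_{L^\infty}>0$, then $M=J$, and there are $\iota\in\{\pm1\}$, $\lambda^*>0$ and $z^*,x^*\in\mathbb R^N$ such that*
$$\big\|u(t)-\iota W_{\lambda^*,z^*}-\iota\,\mathcal T_{J,x^*}(t)\big\|_{\dot H^1}\to0\qquad\text{as }t\to\infty .$$

**Theorem 1.3** (Confinement and conservation laws). *There are $P\in\mathbb R^N$ and $V>0$, depending only on $u$, such that every bubble decomposition of $u$ satisfies the following.*

- (Confinement) $\max_i(\lambda_{i,n}+|z_{i,n}|)\lesssim1$.
- (No total collapse) $\max_i\lambda_{i,n}+\max_{i,j}|z_{i,n}-z_{j,n}|\gtrsim1$.
- (Conservation laws) $\frac1N\sum_i\int x|Q_{i,n}|^{\frac{2N}{N-2}}dx\to P$ *and* $\sum_i\|\Lambda Q_{i,n}\|_{L^2}^2\to V$.

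Call two bubbles in (1.1) *separated* if $|z_{i,n}-z_{j,n}|\gtrsim1$, and *nested* if $|z_{i,n}-z_{j,n}|\lesssim\lambda_{i,n}+\lambda_{j,n}$.

**Theorem 1.4** (Classification of nested collisions). *Suppose that $u$ has one bubble decomposition in which all profiles are $\pm W$, $\max_i\lambda_{i,n}\gtrsim1$, and any two bubbles are separated or nested. Then there are $\iota,\lambda^*,z^*$, finitely many distinct points $x_l$, and integers $h_l\ge2$ such that*
$$\Big\|u(t)-\iota W_{\lambda^*,z^*}-\iota\sum_l\mathcal T_{h_l,x_l}(t)\Big\|_{\dot H^1}\to0\qquad\text{as }t\to\infty .$$

**Corollary 1.5** (Blow-up below three ground states). *If $M<3$, then exactly one of the following holds.*

1. *The solution is bounded on $[1,\infty)\times\mathbb R^N$, and its orbit is precompact in $\dot H^1$.*
2. *It is a tower as in Theorem 1.2(2), with $J=2$.*
3. *There are points $z_1\ne z_2$ such that $u(t)=W_{\lambda(t),z_1}-W_{\lambda(t),z_2}+o_{\dot H^1}(1)$, where*
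$$\lambda(t)^{N-4}=\frac{|z_1-z_2|^{N-2}}{(N-4)\kappa_0\kappa_\infty\,t}.$$

**Remark 1.6** (Optimality). The towers of [5] attain the bound of Theorem 1.2 for every $J$; see also [11]. Proposition 4.2 bounds the concentration of each intermediate portion of the energy as well.

**Remark 1.7** (Relation to the work of Kim and Merle). Theorem 1.3 shows that the boundedness of scales and centers in [12, Assumption 1.3] is automatic. When all profiles are $\pm W$, the two convergent quantities are
$$E[W]\sum_iz_{i}\qquad\text{and}\qquad\|\Lambda W\|_{L^2}^2\sum_i\lambda_i^2+E[W]\sum_i|z_i|^2 .$$
These are the formal conservation laws of [12, Section 1], whose error terms could not be controlled there. Theorems 1.3 and 1.4 together recover the classification of global radial solutions of (NLH) in [11]. The case $h_l\equiv2$ of Theorem 1.4 is the regime of [12, Theorem 1.5]. Results of [12] are used below only for the third alternative of Corollary 1.5.

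**Remark 1.8** (On dimensions). The restriction on $N$ is needed already for one bubble. For $N=6$ the scale can tend to zero or infinity, or oscillate [8]. For $N=5$ the scale and the center can both tend to infinity [9]. See [10] for the radial classification when $N=6$.

**Remark 1.9** (What is not proved). We do not show that the profiles in (1.1) are independent of the sequence in general. Collisions that are not nested obey Theorems 1.2 and 1.3, but their exact rates are not determined here. Finite-time blow-up is not discussed.

### 1.2. Notation

- We write $p=\frac{N+2}{N-2}$, $2^*=p+1$, $f(u)=|u|^{p-1}u$ and $v=\partial_tu$. Thus $Dp=D+2$ and $N=2D+2$.
- The *mass measure* is $\mu_t=\|W\|_{L^{2^*}}^{-2^*}|u(t)|^{2^*}dx$. The *mass* of a bubble $Q$ is $\|Q\|_{L^{2^*}}^{2^*}/\|W\|_{L^{2^*}}^{2^*}=E[Q]/E[W]$.
- The remaining dissipation is $\eta(s)=(\int_s^\infty\|v\|_{L^2}^2dt)^{1/2}$.
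- $\chi$ is a smooth radial cutoff with $0\le\chi\le1$, equal to $1$ on $B_1$ and to $0$ outside $B_2$. We set $\chi_R=\chi(\cdot/R)$.
- Implicit constants may depend on $u$ and on the sequences considered, but not on $n$ or $t$. We write $a_n\ll b_n$ if $a_n/b_n\to0$, and we pass to subsequences without relabeling.

### 1.3. Strategy of the proof and organization of the paper

**Step 1.** *Compactness* (Section 2). At large times, every rescaling of $u$ is close to a stationary solution together with finitely many point masses.

**Step 2.** *Conservation laws for clusters* (Section 3). Formally,
$$\frac d{dt}\int\big(|x|^2e(u)-Du^2\big)=-\int|x|^2v^2 .$$
On a cluster of bubbles, the integral on the left measures the square of the size of the cluster. The right side is controlled by the unweighted dissipation, through an estimate for $\int|x|^4v^2$ and Hardy's inequality. That estimate is coercive exactly when $N>6$. It follows that a cluster of size $\lambda$, with no other bubble within distance $\varrho$, keeps its center and size for all times $\ll\lambda^{2-D}\varrho^D$.

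The idea of combining a weighted energy identity, based on a traceless stress tensor, with decay in a neck comes from Waldron's work on the Yang–Mills flow [14]. The use of the total dissipation to absorb errors follows [3, 11, 12].

**Step 3.** *Induction on the mass* (Section 4). The relation $t\simeq\lambda^{2-D}\varrho^D$ is the recursion (1.2). This gives Theorem 1.3 and the upper bound.

**Step 4.** *Ground states* (Sections 5–7). When the outermost bubble of a cluster is $\pm W$, we compute the flux through the middle of the neck exactly. This is a Pohozaev computation of the type used by Schoen for the Yamabe problem and by Wang and Wei [15] for (NLH). It yields the dynamics of nested bubbles. Finally, a bubble that concentrates at the maximal rate must be driven by a larger bubble that does the same, and this builds the tower from the inside out.

## 2. Limit configurations

We use three known facts.

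**(A)** For $t>0$ the solution is classical. It is continuous in time with values in $L^\infty\cap\dot H^2$, and $C^1$ with values in $\dot H^1$ [3, Section 2]. Moreover $\partial_tv=\Delta v+f'(u)v$.

**(B)** A bubble $Q$ is $C^2$, and $|\nabla^kQ|\lesssim(1+|x|)^{-2D-k}$ for $k\le2$. This is elliptic regularity for $Q$ and its Kelvin transform. Testing the equation with the positive and negative parts of $Q$ and using the sharp Sobolev inequality shows that each nonzero part has mass at least $1$. Hence every bubble has mass at least $1$. By [2], a bubble of mass less than $2$ equals $\pm W_{\lambda,z}$.

**(C)** (Global compactness [13]; see also [7].) If $w_n$ is bounded in $\dot H^1$ and $\Delta w_n+f(w_n)\to0$ in $\dot H^{-1}$, then a subsequence of $w_n$ has an expansion (1.1). By orthogonality, $|w_n|^{2^*}-\sum|Q_{i,n}|^{2^*}$ and $e(w_n)-\sum e(Q_{i,n})$ tend to zero in $L^1$.

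We also use the local energy identity
$$\frac d{dt}\int\phi\,e(u)=-\int\phi v^2-\int v\,\nabla\phi\cdot\nabla u,\qquad\phi\in C_c^\infty(\mathbb R^N).\tag{2.1}$$

**Lemma 2.1** (Palais–Smale property at all times). *The solution is bounded in $\dot H^1$, and $\eta(t)+\|v(t)\|_{\dot H^{-1}}\to0$ as $t\to\infty$.*

*Proof.* The energy is non-increasing and bounded along a sequence $s_n\to\infty$, so $\eta(t)\to0$. By the Sobolev and Hölder inequalities,
$$\|f'(u)v\|_{\dot H^{-2}}\lesssim\|f'(u)\|_{L^{N/2}}\|v\|_{L^2}\lesssim\|u\|_{\dot H^1}^{p-1}\|v\|_{L^2}.$$
Duhamel's formula, with the Cauchy–Schwarz inequality in time on the Fourier side, gives
$$\|v(t)\|_{\dot H^{-1}}\le\|e^{(t-s)\Delta}v(s)\|_{\dot H^{-1}}+C\eta(s)\sup_{[s,t]}\|u\|_{\dot H^1}^{p-1}.\tag{2.2}$$
Choose $s_n$ so that $u(s_n)$ is bounded in $\dot H^1$. Then $\|v(s_n)\|_{\dot H^{-1}}\le A$ for some $A$. The identity $\frac1N\|u\|_{\dot H^1}^2=E[u]+\frac1{2^*}\langle v,u\rangle$ bounds $\|u\|_{\dot H^1}$ as long as $\|v\|_{\dot H^{-1}}\le A+1$. By (2.2) and continuity, this last inequality holds on $[s_n,\infty)$ for large $n$. So $u$ is bounded. Now let $t\to\infty$ and then $s\to\infty$ in (2.2). ∎

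Thus (C) applies to $u(t_n)$ for every $t_n\to\infty$. The masses of the bubbles add up to $M$, and $\mu_t(\mathbb R^N)\to M$.

A *rescaled sequence* is
$$u_n(t,x)=\ell_n^Du(\ell_n^2t,x_n+\ell_nx).$$
We write $v_n=\partial_tu_n$, and $\mu_{n,t}$ for its mass measure. Suppose $\ell_n^2s_n\to\infty$, and decompose $u_n(s_n)$ by (C). Along a subsequence, the parameters of at most one bubble converge in $(0,\infty)\times\mathbb R^N$. Each other bubble concentrates at a point or satisfies $\lambda+|z|\to\infty$. Therefore $u_n(s_n)\to Q$ weakly in $\dot H^1$ and strongly in $L^2_{\rm loc}$, where $Q$ is zero or a bubble. Against compactly supported test functions,
$$\mu_{n,s_n}\rightharpoonup\nu=\frac{|Q|^{2^*}dx}{\|W\|_{L^{2^*}}^{2^*}}+\sum_im_i\delta_{\xi_i},\qquad e(u_n(s_n))\rightharpoonup e(Q)+E[W]\sum_im_i\delta_{\xi_i}.\tag{2.3}$$
The sums are finite, and every $m_i\ge1$. We call $(Q,\nu)$ the *limit configuration* at $s_n$, and the points $\xi_i$ its *atoms*.

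The times $s_n$ are *late* if $\ell_n^2s_n\to\infty$ and $s_n\to\infty$. In that case $\int_{s_n-K}^\infty\|v_n\|_{L^2}^2dt\to0$ for each $K$.

**Lemma 2.2** (Regularity away from atoms). *Let $(Q,\nu)$ be the limit configuration at late times $s_n$. Let $K>0$, and let $\mathcal K$ be a compact set containing no atom. Then $(u_n,\nabla u_n,v_n)-(Q,\nabla Q,0)\to0$ uniformly on $[s_n-K,s_n]\times\mathcal K$.*

*Proof.* If $\tau_n$ is bounded, then $\|u_n(s_n+\tau_n)-u_n(s_n)\|_{L^2}\to0$. By (2.1), the energy densities at these two times have the same limit. So the limit configuration at $s_n+\tau_n$ is again $(Q,\nu)$.

Let $\overline B(y,r)$ contain no atom. On $[-K-1,0]\times\overline B(y,r)$ put
$$d(\tau,x)=\min\{r-|x-y|,\sqrt{\tau+K+1}\}.$$
Suppose that the maximum of $d^D|u_n(s_n+\tau,x)|$ is unbounded in $n$, and let it be attained at $(\tau_n,y_n)$. Rescale around this point by the length $|u_n(s_n+\tau_n,y_n)|^{-1/D}\ll d(\tau_n,y_n)$. The new solutions are bounded by $2^D$ on backward cylinders whose radii tend to infinity, and they have modulus $1$ at the vertex. By interior estimates they have a nonzero limit at the top time. So a bubble of $u_n(s_n+\tau_n)$ concentrates in $\overline B(y,r)$, a contradiction.

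Hence $u_n$ is locally bounded away from the atoms. Interior Schauder estimates then upgrade the convergence in $L^2_{\rm loc}$ to the stated one. ∎

## 3. Conservation laws across a neck

### 3.1. A weighted energy identity

For a weight $\phi$ define
$$\mathcal E_\phi[u]=\int\Big(\phi\,e(u)-\frac D{2N}\Delta\phi\,u^2\Big),\qquad \mathcal F_\phi[u]=-\int\Delta u\,\Big(\nabla\phi\cdot\nabla u+\frac DN\Delta\phi\,u\Big).\tag{3.1}$$
If $\phi$ is smooth and compactly supported, integration by parts gives
$$\mathcal F_\phi[u]=\int\Big(\nabla^2\phi-\frac{\Delta\phi}N\mathrm{Id}\Big)(\nabla u,\nabla u)-\frac D{2N}\int\Delta^2\phi\,u^2.\tag{3.2}$$
The coefficients in (3.2) vanish on any open set where $\phi$ equals one of
$$q\in\{1,x_1,\dots,x_N,|x|^2\}.$$

**Lemma 3.1.** *If $\phi(t,x)$ is Lipschitz in $t$ with values in $C_c^\infty$, then for almost every $t$*
$$\frac d{dt}\mathcal E_\phi[u]=\mathcal E_{\partial_t\phi}[u]-\int\phi v^2+\mathcal F_\phi[u].\tag{3.3}$$

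*Proof.* By (2.1), the identity holds with $-\int v(\nabla\phi\cdot\nabla u+\frac DN\Delta\phi\,u)$ as its last term. Insert $v=\Delta u+f(u)$. Since $1/2^*=D/N$, the contribution of $f(u)$ is $-\frac DN\int\operatorname{div}(|u|^{2^*}\nabla\phi)=0$. ∎

Testing the equation of a bubble $Q$ with $qQ$ gives
$$\mathcal E_q[Q]=\frac1N\int q|Q|^{2^*}+\frac{\Delta q}{2N}\int Q^2 .$$
We define the *moments* of a limit configuration by
$$\mathcal I_q(Q,\nu)=\mathcal E_q[Q]+E[W]\sum_im_iq(\xi_i)=E[W]\int q\,d\nu+\frac{\Delta q}{2N}\int Q^2.\tag{3.4}$$
The first variation of $\mathcal E_{|x|^2}$ at $Q$ in a direction $k$ is $-2\int k\,\Lambda Q$. Differentiating $\mathcal E_{|x|^2}[Q_{\lambda,0}]=\lambda^2\mathcal E_{|x|^2}[Q]$ at $\lambda=1$ therefore gives
$$\mathcal E_{|x|^2}[Q]=\|\Lambda Q\|_{L^2}^2.\tag{3.5}$$
In particular,
$$\mathcal E_{x_a}[W_{\lambda,z}]=E[W]z_a,\qquad\mathcal E_{|x|^2}[W_{\lambda,z}]=\|\Lambda W\|_{L^2}^2\lambda^2+E[W]|z|^2.\tag{3.6}$$

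### 3.2. Conservation of the moments

**Definition 3.2.** Let $u_n$ be a rescaled sequence and $I_n=[a_n,b_n]$, with $a_n$ late. A *neck* on $I_n$ is a sequence of functions $\rho_n:I_n\to(0,\infty]$ with the following properties.

- $\inf\rho_n\to\infty$, and either $\rho_n\equiv\infty$ or $\rho_n^2$ is $1$-Lipschitz.
- There are $L_0\ge1$ and $\theta<1$ such that, for large $n$,
$$\mu_{n,t}\big(\{L_0\le|x|\le\rho_n(t)/L_0\}\big)\le\theta\qquad\text{for all }t\in I_n.\tag{3.7}$$

We put $H_n=\int_{I_n}\rho_n^{-D}dt$.

**Remark 3.3.** Condition (3.7) holds if, along every sequence $s_n\in I_n$, each bubble of $u_n(s_n)$ satisfies $\lambda+|z|\lesssim1$ or $\lambda+|z|\gtrsim\rho_n(s_n)$. Indeed, for any $L_n\to\infty$, the annulus $L_n\le|x|\le\rho_n(s_n)/L_n$ then has mass $o(1)$.

**Proposition 3.4** (Conservation laws). *Let $\rho_n$ be a neck on $I_n$ with $H_n\lesssim1$. Let $(Q,\nu)$ and $(Q',\nu')$ be the limit configurations at $a_n$ and $b_n$. Then $\mathcal I_q(Q',\nu')=\mathcal I_q(Q,\nu)$ for $q=1,x_1,\dots,x_N$. If $H_n\to0$, the same holds for $q=|x|^2$.*

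*Proof.* **Step 1: Smallness in the neck.** All atoms of $\nu$ lie in $\overline B_{L_0}$. By (B), Lemma 2.2 and a diagonal argument, there are $C_0$ and $K_n\to\infty$, with $K_n\le\min\{\inf\rho_n,\sqrt{a_n}\}$, such that
$$|u_n|\le C_0|x|^{-2D}\qquad\text{for }t\in[a_n-K_n,a_n],\quad 2L_0\le|x|\le K_n.\tag{3.8}$$
Define
$$\sigma(t)=\min\{\rho_n(t),(K_n^2+t-a_n)^{1/2}\}\ \text{ on }I_n,\qquad\sigma=K_n\ \text{ on }[a_n-K_n,a_n],\qquad R=\sqrt\sigma .$$
Then $\sigma^2$ is $1$-Lipschitz, and $K_n^2\le\sigma^2\le t$ on $I_n$. Since $D>2$,
$$\int_{I_n}\sigma^{-D}dt\le H_n+CK_n^{2-D}=H_n+o(1).\tag{3.9}$$

Let $\epsilon_0^{p-1}=\frac14$. We claim that, for some $L\ge2L_0$ and all large $n$,
$$|x|^D|u_n|\le\epsilon_0\qquad\text{on }\Omega_n=\{t\in I_n,\ L\le|x|\le\sigma(t)/L\}.\tag{3.10}$$
Otherwise the inequality fails at points $(s_n,y_n)$ with $1\ll|y_n|\ll\sigma(s_n)$. Rescale by $|y_n|$. The new times are late, because $\sigma(s_n)^2\le s_n$. By (3.7), the limit measure gives mass at most $\theta<1$ to $\mathbb R^N\setminus\{0\}$. So the weak limit is zero and there is no atom off the origin. This contradicts Lemma 2.2.

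**Step 2: Sharp decay.** Increase $L$ so that $\epsilon_0L^D\ge C_0$. Put
$$\psi_\sigma=|x|^{-2D}+\sigma^{-D},\qquad\Psi_{L,\sigma}=2\psi_\sigma-L^2|x|^{-N}-L^2|x|^2\sigma^{-D-2}.$$
For $L\le|x|\le\sigma/L$ we have
$$-\Delta\Psi_{L,\sigma}=2NL^2(|x|^{-N-2}+\sigma^{-D-2}),\qquad|\partial_t\Psi_{L,\sigma}|\le N\sigma^{-D-2}.$$
Since $p\le2$, it follows that
$$\psi_\sigma\le\Psi_{L,\sigma}\le2\psi_\sigma,\qquad(\partial_t-\Delta)\Psi_{L,\sigma}\ge L^2\psi_\sigma^p.\tag{3.11}$$
As $(\epsilon_0L^D)^{p-1}=L^2/4$, the function $\epsilon_0L^D\Psi_{L,\sigma}$ is a supersolution of (NLH) on $\Omega_n$. It dominates $|u_n|$ on the lateral boundary by (3.10), and at $t=a_n$ by (3.8). Comparison with $\pm u_n$ gives
$$|u_n|\lesssim|x|^{-2D}+\sigma^{-D}\qquad\text{for }t\in[a_n-K_n,b_n],\quad L\le|x|\le\sigma/L.\tag{3.12}$$

Let $t\in I_n$ and $2L\le|x|\le2R$. The backward parabolic cylinder of radius $|x|/4$ at $(t,x)$ has time depth at most $\sigma(t)/4\le K_n+t-a_n$. For large $n$ it lies in the region of (3.12), and $\sigma\simeq\sigma(t)$ on it. Interior estimates give
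$$|u_n|+|x||\nabla u_n|+|x|^2|v_n|\lesssim|x|^{-2D}\qquad\text{for }t\in I_n,\quad2L\le|x|\le2R.\tag{3.13}$$
In particular,
$$G_n(t):=R^2\int_{R\le|x|\le2R}v_n^2\lesssim\sigma^{-D}.\tag{3.14}$$

**Step 3: Weighted dissipation.** Let $w=|x|^2(1-\chi_{2L})\chi_R$. The equation for $v_n$ gives
$$\frac12\frac d{dt}\int w^2v_n^2=-\int|\nabla(wv_n)|^2+\int\big(|\nabla w|^2+w\partial_tw+f'(u_n)w^2\big)v_n^2 .$$
The terms on the right are estimated as follows.

- Hardy's inequality gives $\int|\nabla(wv_n)|^2\ge D^2\int|x|^{-2}w^2v_n^2$.
- For $4L\le|x|\le R$ we have $|\nabla w|^2=4|x|^{-2}w^2$ and $\partial_tw=0$.
- By (3.10), $f'(u_n)\le|x|^{-2}$ on the support of $w$.
- The region $|x|\le4L$ contributes $O(\|v_n\|_{L^2}^2)$. The region $R\le|x|\le2R$ contributes $O(G_n)$, since $|\partial_tR|\le R^{-3}$.

Because $N\ge7$, we have $D^2-5\ge1$. Hence
$$\frac12\frac d{dt}\int w^2v_n^2+\int|x|^2\chi_R^2v_n^2\lesssim\|v_n\|_{L^2}^2+G_n .$$
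At $t=a_n$ we have $w^2v_n^2\lesssim|x|^{-4D}$ by (3.13), and this is integrable at infinity. Also $wv_n\to0$ pointwise, by Lemma 2.2. So $\int w^2v_n^2(a_n)\to0$, and
$$\int_{I_n}\!\int|x|^2\chi_R^2v_n^2\,dx\,dt\lesssim o(1)+\int_{I_n}G_n\,dt.\tag{3.15}$$

**Step 4: Conclusion.** Use (3.3) with $\phi=q\chi_R^2$, where $q$ has degree $d\le2$. By (3.2) and (3.13),
$$|\mathcal F_\phi[u_n]|\lesssim R^{d-2}\sigma^{-D},\qquad|\mathcal E_{\partial_t\phi}[u_n]|\lesssim R^{d-4}\sigma^{-D}.\tag{3.16}$$
Also by (3.13), the region $|x|\ge r\ge2L$ contributes $O(r^{4-N})$ to $\mathcal E_\phi[u_n]$. So (2.3) shows that $\mathcal E_\phi[u_n]$ converges to $\mathcal I_q(Q,\nu)$ at $a_n$ and to $\mathcal I_q(Q',\nu')$ at $b_n$.

If $d\le1$, both terms in (3.16) have time integral $o(1)$, by (3.9). So does $\int\phi v_n^2$, by (3.15), the Cauchy–Schwarz inequality, and $\int_{I_n}\|v_n\|_{L^2}^2dt\to0$. This proves the first assertion.

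If $q=|x|^2$, we obtain
$$\mathcal I_q(Q',\nu')-\mathcal I_q(Q,\nu)=\int_{I_n}\mathcal F_\phi[u_n]\,dt+O\Big(\int_{I_n}G_n\,dt\Big)+o(1).\tag{3.17}$$
The right side is $O(H_n)+o(1)$, by (3.9), (3.14) and (3.16). ∎

## 4. Proof of Theorem 1.3 and of the first item of Theorem 1.2

The next lemma is stated in the original variables. It applies in both directions of time.

**Lemma 4.1** (Persistence of concentration). *Let $s_n\in I_n=[a_n,b_n]$ with $a_n\to\infty$. Let $\varrho_n\in(0,\infty]$, and suppose*
$$r_n\ll\ell_n\ll\min\{\sqrt{a_n},\varrho_n\},\qquad|I_n|\,\ell_n^{D-2}\varrho_n^{-D}\to0 .$$
*Assume that, for some $m>0$ and $0<\theta<1$,*
$$\mu_{s_n}(B(x_n,r_n))\ge m,\qquad\mu_t(B(x_n,\varrho_n))\le m+\theta\quad\text{for all }t\in I_n .$$
*Then $\liminf_n\inf_{t\in I_n}\mu_t(B(x_n,\ell_n))\ge m$.*

*Proof.* Suppose not. Then there is $0<\epsilon<1-\theta$ such that, along a subsequence, $\mu_t(B(x_n,\ell_n))$ takes the value $m-\epsilon$. Let $s_n'$ be the time closest to $s_n$ at which it does.

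Rescale by $\ell_n$ around $x_n$. Between $s_n$ and $s_n'$, the annulus $1\le|x|\le\varrho_n/\ell_n$ has mass at most $\theta+\epsilon<1$. So $\varrho_n/\ell_n$ is a neck, and $H_n\to0$.

The limit measure at $s_n$ has an atom of mass $m'\ge m$ at the origin, and total mass at most $m+\theta$. It therefore equals $m'\delta_0$, and $\mathcal I_{|x|^2}=0$. By Proposition 3.4 and (3.4), the limit measure at $s_n'$ is also $m'\delta_0$. This contradicts the choice of $s_n'$. ∎

**Proposition 4.2** (Concentration of a given mass). *Let $k\ge1$ be an integer and $m>\max\{0,M-k\}$. There is $c>0$ such that*
$$\sup_{x}\mu_t\big(B(x,ct^{-\alpha_k})\big)\le m\qquad\text{for all large }t.$$

*Proof.* We use induction on $k$. If the statement fails, there are $t_n\to\infty$, $x_n$ and $\epsilon_n\to0$ with
$$\mu_{t_n}\big(B(x_n,\epsilon_n^2t_n^{-\alpha_k})\big)\ge m .$$
Put $\ell_n=\epsilon_nt_n^{-\alpha_k}$, and choose $\theta\in(0,1)$ with $m+\theta>M-k+1$.

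If $k=1$, let $\varrho_n=\infty$. If $k\ge2$, let $\varrho_n=c't_n^{-\alpha_{k-1}}$, where $c'$ is given by the induction hypothesis for the mass $m+\theta$. In both cases $\mu_t(B(x_n,\varrho_n))\le m+\theta$ for all large $t\le t_n$. Moreover $\ell_n\ll\varrho_n$, and (1.2) gives
$$t_n\ell_n^{D-2}\varrho_n^{-D}\lesssim\epsilon_n^{D-2}\to0 .$$
Since $\ell_n\to0$, we can choose $a_n\le t_n$ tending to infinity so slowly that $\sup_x\mu_{a_n}(B(x,\ell_n))\to0$. This contradicts Lemma 4.1 on $[a_n,t_n]$, with $s_n=t_n$. ∎

*Proof of Theorem 1.2(1).* Take any $t_n\to\infty$ and $x_n$, and rescale by $\ell_n=t_n^{-\alpha_J}$ around $x_n$. By Proposition 4.2 with $k=J$ and $m\in(M-J,1)$, the limit configuration has no atoms. By Lemma 2.2, $\ell_n^D|u(t_n,x_n)|$ is bounded. Compact intervals of time are covered by (A). ∎

*Proof of Theorem 1.3.* Total collapse would put mass $M-o(1)$ in a ball of radius $o(1)$. Proposition 4.2 with $k=1$ excludes this.

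**Step 1: No mass at the parabolic scale.** For $s\le t$ and $\epsilon>0$, (2.1) gives
$$\Big|\int\chi_{\epsilon\sqrt t}\,\big(e(u(t))-e(u(s))\big)\Big|\le\eta(s)^2+C\epsilon^{-1}\eta(s).$$
Letting $t\to\infty$ and then $s\to\infty$, we find $\int\chi_{\epsilon\sqrt t}\,e(u(t))\to ME[W]$. Apply (2.3) with $\ell_n=\sqrt{t_n}$ and $x_n=0$, and let $\epsilon\to0$. The limit measure must be $M\delta_0$. So $\mu_t(B_{\epsilon\sqrt t})\to M$ for every $\epsilon>0$.

**Step 2: Confinement.** Let $t_n\to\infty$, $R_n\to\infty$ and $M-\frac12<m<M$. Put $a_n=\min\{t_n,R_n\}$. By Step 1 there are $r_n\ll\ell_n\ll\sqrt{a_n}$ with $\mu_{a_n}(B_{r_n})\ge m$. Lemma 4.1 on $[a_n,t_n]$, with $\varrho_n=\infty$, gives $\liminf\mu_{t_n}(B_{R_n})\ge m$. Hence
$$\lim_{R\to\infty}\limsup_{t\to\infty}\mu_t(\{|x|\ge R\})=0,\tag{4.1}$$
and the parameters of every bubble are bounded.

**Step 3: Conservation laws.** Take $\ell_n=1$ and $x_n=0$. By (4.1), $\rho_n\equiv\infty$ is a neck on any intervals $[a_n,b_n]$ with $a_n\to\infty$. By Proposition 3.4, all limit configurations of $u$ have the same moments $P=(\mathcal I_{x_a})_a$ and $V=\mathcal I_{|x|^2}$. By confinement, (3.4) and (3.5), these are the limits of the two sums in the statement. Finally, $V=0$ would mean total collapse. ∎

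## 5. A ground state in an external field

We now evaluate (3.17) when the cluster consists of a ground state and a point mass.

**Proposition 5.1** (Law of motion). *Let $\rho_n$ be a neck on $I_n=[a_n,b_n]$, with $H_n\lesssim1$ and $\ell_n\rho_n\lesssim1$. Let $\iota\in\{\pm1\}$, and let $\lambda_n\simeq1$, $z_n=O(1)$, $\beta_n=O(1)$ be continuous functions on $I_n$. Assume the following along every sequence $s_n\in I_n$ and every subsequence.*

1. *$u_n(s_n)-\iota W_{\lambda_n(s_n),z_n(s_n)}\rightharpoonup0$, and the limit configuration has no atom off the origin.*
2. *If $\rho_n(s_n)^Du_n(s_n,\rho_n(s_n)\,\cdot)\rightharpoonup\widetilde Q$, then $\beta_n(s_n)\to\widetilde Q(0)$.*

*Then $z_n(b_n)-z_n(a_n)\to0$, and*
$$\lambda_n^{2-D}(b_n)-\lambda_n^{2-D}(a_n)=-(D-2)\kappa_0\,\iota\int_{I_n}\beta_n\rho_n^{-D}dt+o(1).\tag{5.1}$$

*Proof.* The assertion about $z_n$ follows from Proposition 3.4 and (3.6). For (5.1) we keep the notation of the proof of Proposition 3.4, with $\phi=|x|^2\chi_R^2$.

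At times with $t-a_n<\rho_n(t)^2$ we have $\sigma^2\ge\max\{K_n^2,t-a_n\}$. These times contribute $o(1)$ to (3.17). So let $s_n\in I_n$ satisfy $s_n-a_n\ge\rho^2$, where $\rho=\rho_n(s_n)=\sigma(s_n)$. We may assume $(\lambda_n,z_n,\beta_n)(s_n)\to(\lambda,z,\beta)$.

**Step 1: The solution in the neck.** Put
$$S=[s_n-\rho^2/2,s_n]\subset I_n,\qquad U=\iota\kappa_\infty\lambda^D|x|^{-2D}+\beta\rho^{-D}.$$
On $S$ we have $\sigma\simeq\rho_n\simeq\rho$, so $\int_S\rho_n^{-D}dt\to0$. By Proposition 3.4 on subintervals of $S$, and by (3.6), $(\lambda_n,z_n)\to(\lambda,z)$ uniformly on $S$.

Let $\epsilon>0$, let $L'$ be large, and consider $S\times\{L'\le|x|\le\rho/L'\}$. For large $n$, $|u_n-U|\le\epsilon\psi_\rho$ on the lateral boundary, for the following reasons.

- On $|x|=L'$, Lemma 2.2 gives $u_n\to\iota W_{\lambda,z}$ uniformly in $t\in S$. Also $|x|^{2D}W_{\lambda,z}\to\kappa_\infty\lambda^D$ as $|x|\to\infty$.
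- On $|x|=\rho/L'$, apply Lemma 2.2 after rescaling by $\rho$. The times are late because $\ell_n\rho\lesssim1$, and by (3.7) there is no atom in $0<|y|<1/L_0$. The limit $\widetilde Q$ is continuous, and $\widetilde Q(0)=\beta$.

In the whole region, (3.12) gives
$$|u_n-U|\le C(L')^{-D}|x|^{-D},\qquad|(\partial_t-\Delta)(u_n-U)|\le C\psi_\rho^p,$$
with $C$ independent of $L'$. If $\epsilon(L')^2\ge C$, then (3.11) and the maximum principle give
$$|u_n-U|\le\epsilon\Psi_{L',\rho}+C(L')^{-D}e^{(t-s_n+\rho^2/2)\Delta}|x|^{-D}.$$
Since $e^{\tau\Delta}|x|^{-D}\lesssim\tau^{-D/2}$, the right side is at most $3\epsilon\psi_\rho$ when $t\ge s_n-\rho^2/4$ and $L'$ is large. Therefore
$$w_n(\tau,y):=\rho^Du_n(s_n+\rho\tau,\sqrt\rho\,y)\to w_\infty(y):=\iota\kappa_\infty\lambda^D|y|^{-2D}+\beta$$
locally uniformly in $\{\tau\le0,\ y\ne0\}$. The equation is $\partial_\tau w_n=\Delta w_n+\rho^{-1}f(w_n)$. By interior estimates, $\nabla w_n\to\nabla w_\infty$ and $\partial_\tau w_n\to0$. Consequently
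$$\rho^DG_n(s_n)\to0,\qquad\rho^D\mathcal F_\phi[u_n(s_n)]\to\mathcal F_{|y|^2\chi^2}[w_\infty],$$
where the last expression is defined by (3.2).

**Step 2: The flux.** Let $k$ be smooth and equal to $w_\infty-\beta$ for $|y|\ge\frac12$. Then $\Delta k$ is supported where $\chi=1$, and (3.1) gives
$$\mathcal F_{|y|^2\chi^2}[w_\infty]=\mathcal F_{|y|^2\chi^2}[k+\beta]=-2\int\Delta k\,(\Lambda k+D\beta).$$
Scale invariance of the $\dot H^1$ norm gives $\int\Delta k\,\Lambda k=0$. Moreover $k$ has the same flux at infinity as $\iota W_{\lambda,0}$, so $-\int\Delta k=\iota\lambda^D\int W^p$. Hence
$$\mathcal F_{|y|^2\chi^2}[w_\infty]=2\kappa_0\|\Lambda W\|_{L^2}^2\,\iota\lambda^D\beta .$$

**Step 3: Conclusion.** The sequence $s_n$ was arbitrary, so these limits are uniform. We may also replace $b_n$ by any time of $I_n$. By (3.17) and (3.6),
$$\lambda_n^2(t)=Y_n(t)+o(1)\quad\text{uniformly on }I_n,\qquad Y_n(t):=\lambda_n^2(a_n)+2\kappa_0\iota\int_{a_n}^t\lambda_n^D\beta_n\rho_n^{-D}.$$
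Thus $\frac d{dt}Y_n^{1-D/2}=-(D-2)\kappa_0\iota(1+o(1))\beta_n\rho_n^{-D}$. Integration gives (5.1). ∎

## 6. Dynamics of nested families

**Definition 6.1.** Let $h\ge1$. Suppose that each $j\in\{2,\dots,h\}$ has a *parent* $j^-<j$, and that no index other than $1$ has two children. The *depth* is defined by $d(1)=1$ and $d(j)=d(j^-)+1$.

A *nested family* along $t_n\to\infty$ consists of signs $\iota_j$, parameters $(\lambda_{j,n},z_{j,n})$ and *base points* $x_j=x_{j,n}$ such that:

- $\lambda_{j,n}^Du(t_n,z_{j,n}+\lambda_{j,n}\cdot)\rightharpoonup\iota_jW$ and $|z_{j,n}-x_j|\lesssim\lambda_{j,n}$ for all $j$;
- $\lambda_{j,n}\ll\lambda_{j^-,n}$ and $|x_j-x_1|\lesssim\lambda_{1,n}$ for $j\ge2$;
- $x_j=x_{j^-}$ if $d(j)\ge3$, and $|x_i-x_j|\gtrsim\lambda_{1,n}$ if $i\ne j$ both have depth $2$.

It is a *chain* if $j^-=j-1$ and all base points coincide.

The family need not contain all bubbles of $u(t_n)$. By Theorem 1.3, $\lambda_{1,n}\lesssim1$.

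Fix such a family, a number $\theta<1$, and radii $\varrho_n\in(0,\infty]$ with $\varrho_n\gg\lambda_{1,n}$. Compact intervals $I_n\ni t_n$ are *admissible* if $\min I_n\to\infty$ and
$$\mu_t(B(x_1,\varrho_n))\le h+\theta\qquad\text{for all }t\in I_n.\tag{6.1}$$
The *time scales* of the family are
$$T_{1,n}=\lambda_{1,n}^{2-D}\varrho_n^D,\qquad T_{j,n}=\lambda_{j,n}^{2-D}\lambda_{j^-,n}^D\quad(j\ge2).$$

To follow a ground state in time, fix $Z_0,\dots,Z_N\in C_c^\infty(B_1)$ dual in $L^2$ to $\Lambda W,\partial_1W,\dots,\partial_NW$. Given a sign $\iota$, call $(\lambda,z)$ *fitted* at time $t$ if $g=\iota\lambda^Du(t,z+\lambda\cdot)-W$ satisfies
$$\|g\|_{L^2(B_1)}\le\delta_0,\qquad\langle g,Z_a\rangle=0\quad(0\le a\le N).$$
For $\delta_0$ small, the implicit function theorem gives three facts.

- Parameters for which $g\rightharpoonup0$ become fitted after a change of size $o(\lambda)$.
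- If the parameters are fitted and $W+g=\pm W_{\lambda',z'}$, then $g=0$.
- Fitted parameters continue as a $C^1$ curve until $\|g\|_{L^2(B_1)}$ reaches $\delta_0$. Differentiating the orthogonality conditions gives
$$|\dot\lambda|+|\dot z|\lesssim\|v\|_{L^2}.\tag{6.2}$$

Fitted parameters also satisfy $\lambda^{-D}\lesssim\|u(t)\|_{L^\infty}$, so $\lambda$ cannot vanish in finite time. We take the parameters of our family to be fitted at $t_n$.

**Proposition 6.2** (Persistence and dynamics). *Let $I_n$ be admissible, with $|I_n|\lesssim\min_jT_{j,n}$. For large $n$, the parameters extend to fitted curves $(\lambda_j(t),z_j(t))$ on a compact interval $I_n'$, with $t_n\in I_n'\subset I_n$. The following hold uniformly on $I_n'$.*

**(a)** *The ratio $\lambda_1(t)/\lambda_{1,n}$ lies in $[\frac12,2]$. It equals $\frac12$ or $2$ at each endpoint at which $I_n'$ stops short of $I_n$. Moreover $z_1(t)-z_{1,n}=o(\lambda_{1,n})$. If $|I_n|\ll T_{1,n}$, then $\lambda_1(t)/\lambda_{1,n}\to1$ and $I_n'=I_n$.*

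**(b)** *We have $\lambda_j(t)\gtrsim\lambda_{j,n}$. Along any $s_n\in I_n'$, the curves give a nested family with the same signs and base points. Every other bubble of $u(s_n)$ satisfies $\lambda+|z-x_1|\gtrsim\varrho_n$; there is none if $\varrho_n=\infty$.*

**(c)** *For $j\ge2$ put $y_j=\lambda_j^{2-D}$ and $\omega_j=(D-2)\kappa_0W_{\lambda_{j^-},z_{j^-}}(x_j)$. For all $s,t\in I_n'$,*
$$y_j(t)-y_j(s)=-\iota_j\iota_{j^-}\int_s^t\omega_j+o\big(y_j(s)+y_j(t)\big),\qquad z_j(t)-z_j(s)=o\big(\lambda_j(s)+\lambda_j(t)\big).\tag{6.3}$$

*Proof.* Let $\eta_n=\eta(\min I_n)$. Choose $\delta_n\to0$ with
$$\delta_n\gg\eta_n^{2/D}+\max_{j\ge2}\lambda_{j,n}/\lambda_{j^-,n}.$$
Let $K$ be a large constant. Define $I_n'$ as the maximal subinterval of $I_n$ around $t_n$ on which the fitted curves exist and
$$\tfrac12\le\lambda_1/\lambda_{1,n}\le2,\qquad|z_j-x_j|\le K\lambda_j,\qquad\lambda_j\le\delta_n\lambda_{j^-}\quad(j\geq2).\tag{6.4}$$

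**Step 1: Structure on $I_n'$.** Let $s_n\in I_n'$. By (6.4), the $h$ sequences of parameters are asymptotically orthogonal. Each gives a nonzero weak limit, because it is fitted. They therefore correspond to $h$ distinct bubbles of $u(s_n)$. By (6.1), each of these has mass at most $1+\theta<2$. By (B) and the fitting, the weak limits are exactly $\iota_jW$. In particular, $\|g\|_{L^2(B_1)}\to0$ for each curve.

By (6.1) again, no further bubble satisfies $\lambda+|z-x_1|\ll\varrho_n$. This proves (b), except for the lower bound on $\lambda_j$.

**Step 2: The index $1$.** Rescale by $\lambda_{1,n}$ around $x_1$. By Step 1 and Remark 3.3, $\varrho_n/\lambda_{1,n}$ is a neck, with $H_n\le|I_n|/T_{1,n}$. Along a subsequence the rescaled base points converge. The positions and masses of the atoms are then the same at all times. Proposition 3.4 and (3.6) give $z_1(t)-z_{1,n}=o(\lambda_{1,n})$. If $|I_n|\ll T_{1,n}$, they also give $\lambda_1(t)/\lambda_{1,n}\to1$.

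**Step 3: Proof of (6.3).** Fix $j\ge2$ and put
$$r(t)^2=\inf_{t'\in I_n'}\big(\lambda_{j^-}(t')^2+|t-t'|\big).$$
The function $r^2$ is $1$-Lipschitz. By (6.2), $|\lambda_{j^-}(t)-\lambda_{j^-}(t')|\lesssim\eta_n|t-t'|^{1/2}$. Hence $r=(1+o(1))\lambda_{j^-}$.

First consider intervals $[s,t]$ on which $\max y_j\le4\min y_j$. Rescale by $\lambda_j(s)$ around $x_j$. By Step 1, the descendants of $j$ concentrate at the origin, and every remaining bubble other than $j$ satisfies $\lambda+|z-x_j|\gtrsim r$. So $r/\lambda_j(s)$ is a neck. Assumptions 1 and 2 of Proposition 5.1 hold with
$$\beta_n=\iota_{j^-}\,r^DW_{\lambda_{j^-},z_{j^-}}(x_j),$$
which has a fixed sign and satisfies $|\beta_n|\simeq1$.

Moreover $H_n\lesssim1$. Otherwise we could apply (5.1) on a subinterval where $H_n$ equals a large constant, and $y_j$ would change by more than a factor $4$. Proposition 5.1 now gives (6.3) on such intervals.

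For a general interval $[s,t]$, suppose first that $\iota_j\iota_{j^-}=-1$. Starting from $s$, cut the interval each time $y_j$ has changed by a factor $2$. By the case just treated, $y_j$ has doubled at each cut. The errors therefore form geometric series, with sums $o(y_j(t))$ and $o(\lambda_j(s))$. If $\iota_j\iota_{j^-}=1$, do the same backward from $t$.

**Step 4: Closing the bootstrap.** Since $W\le1$, (6.3) gives
$$y_j(t)\le2y_j(t_n)+C|I_n|\sup_{I_n'}\lambda_{j^-}^{-D}.$$
Using $|I_n|\lesssim T_{j,n}$ and induction on the depth, we get $\lambda_j(t)\ge c\lambda_{j,n}$ for large $n$, with $c$ independent of $K$. By Step 2 and (6.3), it follows that $|z_j-x_j|\le C'\lambda_j$, with $C'$ independent of $K$. Fix $K>C'$.

Suppose that $\lambda_j(s)=\delta_n\lambda_{j^-}(s)$ at some time $s$. At $t_n$ this ratio is $o(\delta_n)$. Move from $s$ toward $t_n$, until the first time $t$ at which $\lambda_j$ or $\lambda_{j^-}$ has changed by a factor $2$. By (6.3),
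$$|t-s|\lesssim\lambda_j(s)^{2-D}\lambda_{j^-}(s)^D=\lambda_j(s)^2\delta_n^{-D}.$$
Then (6.2) gives
$$\lambda_j(s)\lesssim\eta_n|t-s|^{1/2}\lesssim\eta_n\delta_n^{-D/2}\lambda_j(s)\ll\lambda_j(s),$$
which is absurd. So only the first condition in (6.4) can end the interval $I_n'$ before $I_n$ ends. ∎

**Corollary 6.3** (No fast time scale). *If $[t_n/2,2t_n]$ is admissible and $T_{1,n}\gtrsim t_n$, then $T_{j,n}\gtrsim t_n$ for all $j$.*

*Proof.* Otherwise $T_n=\min_jT_{j,n}\ll t_n$ along a subsequence. We may assume that each ratio $T_{i,n}/T_n$ converges in $[1,\infty]$. Let $j$ be the smallest index with $T_{j,n}\simeq T_n$. Then $j\ge2$.

Apply Proposition 6.2 on $I_n=[t_n-AT_n,t_n+AT_n]$, with $A$ a large constant. For $i<j$ we have $|I_n|\ll T_{i,n}$. So $I_n'=I_n$, and $(\lambda_i,z_i)$ varies by $o(\lambda_{i,n})$. In particular $\omega_j\ge c\lambda_{j^-,n}^{-D}$, with $c$ independent of $A$. At one of the two endpoints of $I_n$, (6.3) gives
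$$(1+o(1))y_j\le(1+o(1)-c'A)\,y_j(t_n),$$
with $c'>0$ independent of $A$. This is impossible for large $A$. ∎

## 7. Proof of the classification results

### 7.1. Proof of Theorem 1.4

**Step 1: The nested family.** By Theorem 1.3 we may assume that all parameters in the given decomposition converge. By orthogonality, exactly one bubble has a positive limiting scale. Give it the index $1$, and let $(\lambda_{1,n},z_{1,n})\to(\lambda^*,z^*)$. For $j\ge2$, let $z_{j,n}\to x_j^*$.

The concentrating bubbles with a given limit point are pairwise nested. By orthogonality, they can be ordered so that the ratios of successive scales tend to zero. They form one branch attached to the index $1$, and we take the center of the smallest as their common base point. With $x_1=z_{1,n}$, we obtain a nested family with $h=M=J$.

Take $\varrho_n=\infty$ and $\theta=\frac12$. Then (6.1) holds at all large times, and Corollary 6.3 gives $T_{j,n}\gtrsim t_n$.

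**Step 2: Going backward to arbitrary times.** Let $s_n\to\infty$ be any sequence. Replace $t_n$ by a subsequence so sparse that $t_n\ge s_n$ and
$$\lambda_{j,n}+|z_{j,n}-x_j^*|\ll s_n^{-\alpha_J}\qquad(j\ge2).$$
Apply Proposition 6.2 on $[a_n,t_n]$, where $a_n=\log s_n$. By (a), the curves exist on the whole interval, and $(\lambda_1,z_1)\to(\lambda^*,z^*)$ uniformly.

By Theorem 1.2(1), $\lambda_j(t)\gtrsim t^{-\alpha_J}$. Hence $y_j(a_n)\ll s_n$. Together with (6.3), the same bound gives
$$|z_j(t)-x_j^*|+|x_j-x_j^*|\ll\lambda_j(t)\qquad\text{for }t\in[a_n,s_n],\ j\ge2.\tag{7.1}$$
Since $W(0)=1$, it follows that on $[a_n,s_n]$
$$\frac{\omega_j}{(D-2)\kappa_0}=\begin{cases}(1+o(1))\,W_{\lambda^*,z^*}(x_j^*)&\text{if }d(j)=2,\\[2pt](1+o(1))\,y_{j^-}^{D/(D-2)}&\text{if }d(j)\ge3.\end{cases}$$

**Step 3: Signs and scales.** Let $c_k$ be given by (1.3) with $x=x_j^*$. We show by induction on $k=d(j)\geq 2$ that $\iota_j=-\iota_{j^-}$ and
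$$y_j(t)=c_k^{2-D}t^{(D-2)\alpha_k}+o\big(s_n^{(D-2)\alpha_k}\big)\qquad\text{on }[a_n,s_n].\tag{7.2}$$
By Step 2, the induction hypothesis when $k\ge3$, and (1.2)–(1.3), the integral $\int_{a_n}^t\omega_j$ equals the right side of (7.2). Use (6.3) with $s=a_n$. Since $y_j(s_n)>0$ and $y_j(a_n)\ll s_n\le s_n^{(D-2)\alpha_k}$, we must have $\iota_j\iota_{j^-}=-1$. Then (7.2) follows.

At $t=s_n$, (7.1) and (7.2) give
$$\lambda_j=(c_k+o(1))s_n^{-\alpha_k},\qquad z_j=x_j^*+o(\lambda_j).$$
By (b), $u(s_n)$ has no other bubble. So the asserted expansion holds along $s_n$. Its constants were fixed in Step 1, and $s_n$ was arbitrary. ∎

### 7.2. Proof of the second item of Theorem 1.2

Fix $\theta\in(M-J,1)$. By Proposition 4.2 there is $c>0$ such that, for all large $t$,
$$\mu_t(\mathbb R^N)\le J+\theta,\qquad\sup_x\mu_t(B(x,ct^{-\alpha_k}))\le J-k+\theta\quad(1\le k\le J).\tag{7.3}$$
We prove the following statement for $k=J,J-1,\dots,1$.

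> $(\mathrm C_k)$ Along some $t_n\to\infty$ there is a chain of $h=J-k+1$ ground states with $\lambda_{1,n}\simeq t_n^{-\alpha_k}$.

**Step 1: Proof of $(\mathrm C_J)$.** Choose $t_n\to\infty$ and $x_n$ with $|u(t_n,x_n)|\gtrsim t_n^{D\alpha_J}$. Rescale by $t_n^{-\alpha_J}$ around $x_n$. By (7.3), the limit configuration has no atoms and has mass at most $1+\theta$. By Lemma 2.2, its weak limit is nonzero. So it is $\pm W_{\lambda,z}$, by (B).

**Step 2: The outer scale of the chain must move.** Assume $(\mathrm C_k)$ with $k\ge2$, and let $x_n$ be the base point. Put $\varrho_n=c(2t_n)^{-\alpha_{k-1}}$. By (7.3), condition (6.1) holds for all large $t\le2t_n$. By (1.2), $T_{1,n}\simeq t_n$. So Corollary 6.3 allows us to apply Proposition 6.2 on $I_n=[\epsilon t_n,t_n]$, for any fixed $\epsilon\in(0,1)$.

Suppose $I_n'=I_n$ for infinitely many $n$. At time $\epsilon t_n$, the outer bubble has scale at most $2\lambda_{1,n}$ and center $z_{1,n}+o(\lambda_{1,n})$. The other $h-1$ bubbles are concentrated at $x_n$. Hence there is $C$, independent of $\epsilon$, such that
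$$\mu_{\epsilon t_n}\big(B(x_n,Ct_n^{-\alpha_k})\big)>h-1+\theta=J-k+\theta$$
for these $n$, once they are large. If $c\epsilon^{-\alpha_k}>C$, this contradicts (7.3). Fix such an $\epsilon$. By (a), $\lambda_1$ changes by a factor $2$ on $I_n'$.

**Step 3: A larger bubble is responsible.** Suppose that $\varrho_n^Du(s_n,x_n+\varrho_n\cdot)\rightharpoonup0$ along every sequence $s_n\in I_n'$. Rescale by $\lambda_{1,n}$ around $x_n$. By (b), Proposition 5.1 applies with $\rho_n=\varrho_n/\lambda_{1,n}$ and $\beta_n=0$. It shows that $\lambda_1$ varies by $o(\lambda_{1,n})$, contrary to Step 2.

So this weak limit is a bubble $\widetilde Q$ along some $s_n\in I_n'$. The corresponding limit configuration has an atom of mass at least $h$ at the origin. By (7.3), its total mass is at most $h+1+\theta$. Here we use the first bound in (7.3) if $k=2$, and the second with index $k-2$ otherwise. Thus $\widetilde Q$ has mass less than $2$, and $\widetilde Q=\pm W_{\lambda,z}$. Adding it to the chain at the times $s_n\simeq t_n$ proves $(\mathrm C_{k-1})$.

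**Step 4: Conclusion.** The chain in $(\mathrm C_1)$ has mass $J>M-1$, so it contains all the bubbles of $u(t_n)$. Hence $M=J$. Its bubbles are pairwise nested, and $\lambda_{1,n}\simeq1$. Theorem 1.4 applies, and all the concentrating bubbles have the same limit point. ∎

### 7.3. Proof of Corollary 1.5

Suppose first that every bubble decomposition of $u$ has only one bubble. By Theorem 1.3, its parameters stay in a compact subset of $(0,\infty)\times\mathbb R^N$. So the orbit is precompact in $\dot H^1$. No limit configuration with $\ell_n=1$ has an atom, and Lemma 2.2 gives the $L^\infty$ bound.

Otherwise some decomposition has two bubbles. Each has mass less than $2$, so both profiles are $\pm W$. By Theorem 1.3 we may assume that their parameters converge. If one limiting scale is positive, the bubbles are nested, and Theorem 1.4 gives the second alternative.

If both scales tend to zero, Theorem 1.3 shows that the centers converge to distinct points $z_1,z_2$. This is Assumption 1.3 of [12]. For two bubbles, [12, Theorems 1.5 and 1.7, Remark 1.10] gives
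$$u(t)=\sum_{i=1}^2\iota_iW_{\lambda_i(t),z_i(t)}+o_{\dot H^1}(1),\qquad z_i(t)\to z_i,$$
with the following dichotomy. Either one scale has a positive limit, or $t^{1/(N-4)}(\lambda_1,\lambda_2)$ approaches the set of positive solutions $(\gamma_1,\gamma_2)$ of
$$\gamma_1^{D-2}\gamma_2^D=\gamma_2^{D-2}\gamma_1^D=-\frac{\iota_1\iota_2|z_1-z_2|^{N-2}}{(N-4)\kappa_0\kappa_\infty}.$$
In the latter case $|z_i(t)-z_i|=o(\lambda_i(t))$, as shown in [12, Section 7.4].

The first possibility is excluded, because both scales tend to zero along our sequence. The second forces $\iota_1=-\iota_2$ and $\gamma_1=\gamma_2$. This is the third alternative. ∎
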